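\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\gy}[1]{\langle #1\rangle}
\newcommand{\norme}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{remark}[theorem]{REMARK}
\newtheorem{definition}[theorem]{DEFINITION}

\begin{document}

\title{Stability estimates uniform in the magnetic field\\ and the derivation of nonlinear gyrokinetics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the nonlinear electrostatic gyrokinetic equations from the three-dimensional magnetized Vlasov--Poisson system. The external field is non-uniform and may have the sheared toroidal geometry of a tokamak or a stellarator. The background is a local Maxwellian with density and temperature gradients. For well-prepared data, every bounded weak solution follows the gyrokinetic solution for as long as the latter is regular. When the Debye length is comparable to the Larmor radius, the relative error is of the order of the Larmor radius. When their ratio tends to zero slowly, the limit is the usual quasineutral model. The proof rests on a relative entropy stability estimate whose constants do not depend on the magnetic field. We also prove that the gyrokinetic equations are locally well posed, uniformly down to the quasineutral case.
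\end{abstract}

\section{Introduction}

Quantitative stability theory for Vlasov equations goes back to Dobrushin \cite{D79} for smooth potentials and to Loeper \cite{L06} for the Coulomb potential. Loeper's estimate was sharpened by Iacobelli \cite{I22}. One of the main uses of such estimates is to justify singular limits, in particular the quasineutral limit \cite{HKI17,I26}. With this application in mind, Rege \cite{R24} extended them to the Vlasov--Poisson system with a non-uniform external magnetic field; see also \cite{BGIJ}. His estimates deteriorate when the field is strong: for a field of size $1/\delta$, the growth rate itself contains a factor $e^{Ct/\delta}$.

The singular limit that matters most for magnetic confinement has precisely such a field. In the \emph{gyrokinetic ordering}, the Larmor radius, the wavelength of the fluctuations across the field and their amplitude are all of size $\delta\ll1$, while the wavelength along the field and the time scale are of size $1$. The limit equations were obtained formally by Catto \cite{C78} in the linear case and by Frieman and Chen \cite{FC82} in the nonlinear case. They are the standard model of turbulence in fusion plasmas \cite{BCH95,BH07,A13}.

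The rigorous theory has dealt with other regimes. Guiding center limits, in which the Larmor radius is negligible compared with the wavelength, are proved for instance in \cite{GSR99,Br00,GSR03,Bo19}. Finite Larmor radius limits are studied in \cite{FS01,Bo09,HK10} for a uniform field, and the limit models there do not contain the polarization of a background plasma. For curved fields there are precise averaging theorems when the electric field is given \cite{P18,FR20}. Hauray and Nouri \cite{HN11} proved well-posedness for a two-dimensional gyrokinetic model with diffusion. To our knowledge, the nonlinear self-consistent equations of \cite{FC82} have not been derived from the Vlasov--Poisson system, even for a uniform field.

In this paper we give such a derivation in the electrostatic case and in toroidal geometry. The limit contains the gyroaveraged $E\times B$ nonlinearity, the polarization, the mirror force, the curvature and $\nabla B$ drifts, the magnetic shear, and the drive by density and temperature gradients. There are two difficulties. First, the cyclotron and plasma frequencies are at least of order $1/\delta$, so a stability estimate must not see either of them. We use a relative entropy weighted by the temperature \emph{at the guiding center}. This weight is almost constant along trajectories, and the magnetic field then enters the estimate only through the residuals of the approximate solution. Second, the limit equation has an energy structure only for the Maxwellian weight, whereas derivatives along the orbits of fast particles can grow like $e^{C\abs{v}t}$. We solve it by truncating in velocity and playing this growth against the Gaussian tail.

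Several ingredients are borrowed. The expansion is the classical one of \cite{C78,FC82}, and our functional is a nonlinear version of the gyrokinetic free energy (see \cite{A13}). The relative entropy and modulated energy methods are those of \cite{Y91,Br00}, and energy--Casimir functionals were applied to the quasineutral limit in \cite{HKH15}. The gain of half a derivative by gyroaveraging was used in \cite{HN11}.

We will measure distances between distribution functions with the following quantity.

\begin{definition}
For $f\geq0$ and $g>0$, the relative entropy density is $\eta(f|g)=f\log(f/g)-f+g$.
\end{definition}

\textbf{Outline of the paper:} In Section \ref{sec:GK} we state the main results and prove the gyrokinetic limit, taking the stability estimate for granted. That estimate is stated and proved in Section \ref{sec:stab}. In Section \ref{sec:WP} we construct solutions of the gyrokinetic equations.

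\section{The gyrokinetic limit of the magnetized Vlasov--Poisson system}\label{sec:GK}

Let $\T=\R/2\pi\Z$. For $(x,v)\in\T^3\times\R^3$ we consider
\begin{equation}\label{VPB}\tag{VPB}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\left(-\nabla_xU+\delta^{-1}v\wedge B\right)\cdot\nabla_vf=0,\\
&\A U:=(\tau-\lambda^2\delta^2\Delta_x)U=\rho_f-n,\qquad \rho_f=\textstyle\int f\,dv .
\end{aligned}
\right.
\end{equation}
Here $\delta$ is the Larmor radius, with $1/\delta$ an integer, and $\lambda\delta$ is the Debye length, with $0<\lambda\leq1$. The function $n(x)$ is the density of a neutralizing background. The case $\tau=0$ is the electron model, and $\tau>0$ describes ions with adiabatic electrons. We write $\norme{U}_\A^2=\int(\tau U^2+\lambda^2\delta^2\abs{\nabla U}^2)\,dx$.

A \emph{weak solution} is a bounded, nonnegative, weakly continuous distributional solution whose energy $\mathcal E=\frac12\iint\abs{v}^2f+\frac12\norme{U}_\A^2$ satisfies $\mathcal E(t)\leq\mathcal E(0)<\infty$. Since the magnetic force does no work, global weak solutions are provided by Arsen'ev's construction \cite{A75}.

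\medskip
\noindent\textbf{The geometry.} The field $B(x)$ is smooth and divergence free, and $\Lambda\subset\T^3$ is a compact union of field lines. We assume that $B\neq0$ near $\Lambda$ and that a neighborhood of $\Lambda$ is covered by finitely many charts, each carrying a smooth submersion $Y=(Y_1,Y_2)$ with values in $\T^2$ such that
\begin{equation}\label{geo}
B\cdot\nabla Y_j=0,\qquad\text{and}\quad Y'=AY\ \text{ with }A\in GL_2(\Z)\ \text{ on each component of an overlap}.
\end{equation}
The main example is a toroidal shell of nested flux surfaces, on which
\[
B=\nabla\psi\wedge\n\!\abla\big(\omega_1-\iota(\psi)\omega_2\big)
\]
in straight field line angles $\omega_1,\omega_2$, with shear $\iota'\neq0$. We take $Y=(2\pi\iota,\ \omega_1-\iota\omega_2)$ for each local branch of $\omega_2$. Changing the branch replaces $Y_2$ by $Y_2-Y_1$, which is the twist-and-shift condition of \cite{BCH95}. Another example is $B=\nabla Y_1\wedge\nabla Y_2$ for a submersion $Y:\T^3\to\T^2$, with $\Lambda=\T^3$. This includes the uniform field.

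The density $n$ and the temperature $\theta$ are smooth, positive, constant along field lines, and locally constant outside $\Lambda$. We set
\[
M=n(2\pi\theta)^{-3/2}e^{-\abs{v}^2/2\theta},\qquad \kappa=\theta\,\nabla_x\log M .
\]

\noindent\textbf{The limit equations.} Fluctuations depend on a fast variable $X\in\T^2$, which transforms like $Y$ between charts, and they vanish for $x\notin\Lambda$. Thus it makes sense to evaluate them at $X=Y(x)/\delta$. Derivatives in $x$ are taken at fixed $X$, and
\[
\nabla_\perp=\nabla Y_1\,\partial_{X_1}+\nabla Y_2\,\partial_{X_2},\qquad \Delta_\perp=\nabla_\perp\cdot\nabla_\perp .
\]
Let $b=B/\abs{B}$, $v_\parallel=v\cdot b$, $v_\perp=v-v_\parallel b$ and $\varrho=v\wedge b/\abs{B}$. With $a=(\varrho\cdot\nabla Y_1,\varrho\cdot\nabla Y_2)$, we pass between particle and guiding center positions by
\[
H^\sharp(x,X,v)=H(x,X+a,v),\qquad H^\flat(x,X,v)=H(x,X-a,v).
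\]
We denote by $\gy{\cdot}$ the average over the rotations of $v$ about $b(x)$, and we call a function \emph{gyrotropic} if it is invariant under these rotations. The gyrokinetic equations for a gyrotropic function $h(t,x,X,v)$ and a potential $\phi(t,x,X)$ are
\begin{equation}\label{GK}\tag{GK}
\left\{
\begin{aligned}
&\partial_t(h-J\phi)+Dh+(v_d+v_E)\cdot(\nabla_\perp h+\kappa)=0,\\
&\Big(\tau+\frac n\theta-\lambda^2\Delta_\perp\Big)\phi=\frac1\theta\int h^\sharp M\,dv ,
\end{aligned}
\right.
\end{equation}
where $J\phi=\gy{\phi^\flat}$, $Dh=\gy{v\cdot\nabla_xh}$ and
\[
v_E=\frac{b}{\abs{B}}\wedge\nabla_\perp J\phi,\qquad
v_d=\frac{b}{\abs{B}}\wedge\Big(v_\parallel^2\,(b\cdot\nabla)b+\frac{\abs{v_\perp}^2}{2}\frac{\nabla\abs{B}}{\abs{B}}\Big).
\]
The operator $D$ is the streaming $v_\parallel b\cdot\nabla$ at fixed energy and magnetic moment, so it includes the mirror force. In \eqref{GK} we also allow $\lambda=0$. Throughout the paper we are in one of two cases:
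\begin{itemize}
\item[(a)] $\tau>0$;
\item[(b)] $\tau=0$, $n=\theta=1$, and $h$ has zero average in $X$.
\end{itemize}

\begin{definition}
A solution of \eqref{GK} on $[0,T]$ is regular with constant $K$ if $h$ and $\phi$ are of class $C^6$ in all their variables, with derivatives up to order $6$ bounded by $Ke^{K\abs{v}}$ and by $K$ respectively.
\end{definition}

\subsection{Main result}

To a regular solution we associate, with $X=Y(x)/\delta$,
\[
f_\delta=M\max\Big\{\frac12,\ 1+\frac\delta\theta\big(\varrho\cdot\kappa+h^\sharp-\phi\big)\Big\},\qquad U_\delta=\delta\phi .
\]
The maximum only serves to keep $f_\delta$ positive at very large velocities. For a weak solution $f$ of \eqref{VPB} we set
\[
\Dd(t)=\iint\eta(f|f_\delta)\,dx\,dv+\norme{U-U_\delta}_\A^2 .
\]
The fluctuation has size $\delta$, so the limit is justified as soon as $\Dd=o(\delta^2)$.

\begin{theorem}\label{theo:main}
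Let $T,K,C_0>0$ and $3<\gamma<4$. There exist $C,\delta_0>0$, independent of $\lambda$, with the following property. Let $0<\lambda\leq1$ and $\delta\leq\delta_0$. Let $(h,\phi)$ be a regular solution of \eqref{GK} on $[0,T]$ with constant $K$, and let $f\leq C_0$ be a weak solution of \eqref{VPB}. If
\begin{equation}\label{small}
e^{C/\lambda}\big(\Dd(0)+\delta^4\big)\leq\delta^\gamma,
\end{equation}
then for all $t\in[0,T]$,
\begin{equation}\label{concl}
\Dd(t)\leq e^{C/\lambda}\big(\Dd(0)+\delta^4\big).
\end{equation}
\end{theorem}

Regular solutions exist, uniformly in $\lambda$.

\begin{theorem}\label{theo:WP}
Let $h^{in}$ be smooth, gyrotropic and supported in $\Lambda$, with zero average in $X$ in case (b). Assume that $\abs{\partial^\alpha h^{in}}\leq C_\alpha e^{C_\alpha\abs{v}}$ for all $\alpha$. Then there exist $T,K>0$ such that, for every $\lambda\in[0,1]$, \eqref{GK} has a unique regular solution $(h_\lambda,\phi_\lambda)$ on $[0,T]$ with datum $h^{in}$, and it has constant $K$. It depends continuously on $\lambda$ for locally uniform convergence.
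\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{theo:WP}, let $\delta\to0$ and $\lambda\to\lambda_0\in[0,1]$ with $\lambda\abs{\log\delta}\to\infty$. Let $f$ be uniformly bounded weak solutions of \eqref{VPB} with $\Dd(0)=O(\delta^{\gamma'})$ for some $\gamma'>3$, where $\Dd$ is defined with $(h_\lambda,\phi_\lambda)$. Then
\[
\sup_{[0,T]}\ \Big\lVert\frac{f-M}{\delta}-\frac M\theta\big(\varrho\cdot\kappa+h_{\lambda_0}^\sharp-\phi_{\lambda_0}\big)\Big|_{X=Y/\delta}\Big\rVert_{L^1_{x,v}}\longrightarrow0 .
\]
If $\lambda=\lambda_0>0$ is fixed and $\Dd(0)=O(\delta^4)$, this quantity is $O(\delta)$.
\end{corollary}

Some comments on these statements are in order.

\begin{remark}
Data with $\Dd(0)=O(\delta^4)$ exist. One can take $f(0)=f_\delta\,(n+\A U_\delta)/\rho_{f_\delta}$ at $t=0$. Then $U(0)=U_\delta(0)$, and the last factor is $1+O(\delta^2)$ by Step 3 below. No regularity is required of $f$, and \eqref{small} allows rough perturbations of polynomial size in $\delta$. The Wasserstein results \cite{HKI17,I22} on the quasineutral limit use a weaker distance but need exponentially small perturbations.
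\end{remark}

\begin{remark}
System \eqref{GK} is the electrostatic, collisionless form of the equations in \cite{FC82,A13}, with non-adiabatic part $hM/\theta$. In terms of $g=h-J\phi$, its second equation reads
\[
\Big(\tau+\frac n\theta(1-\Gamma_0)-\lambda^2\Delta_\perp\Big)\phi=\frac1\theta\int g^\sharp M\,dv,\qquad \Gamma_0=\frac1n\int J^2M\,dv,
\]
which displays the usual polarization term. The term $v_E\cdot\kappa$ is the gradient drive, and $v_d\cdot\kappa$ is the neoclassical source for the average of $h$ in $X$. We do not assume that the profiles $n,\theta$ are linearly stable.
\end{remark}

\begin{remark}
The data are well prepared: cyclotron oscillations such as Bernstein waves are absent at order $\delta$. We do not treat ill-prepared data, the regime $\lambda\ll1/\abs{\log\delta}$, or the global regularity of \eqref{GK}.
\end{remark}

\subsection{Preliminaries and notations}

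Let $\Omega=(v\wedge B)\cdot\nabla_v$. If $\mathcal R_\vartheta$ denotes the flow of $v\mapsto v\wedge b$ and $\gy{S}=0$, then
\begin{equation}\label{Omegainv}
H=\frac1{2\pi\abs{B}}\int_0^{2\pi}\vartheta\,S(\mathcal R_\vartheta v)\,d\vartheta\quad\text{solves}\quad\Omega H=S,
\end{equation}
and $H$ is as regular as $S$. All the geometry that we need is contained in the next lemma.

\begin{lemma}\label{lem:gc}
Let $Z(x)$ satisfy $B\cdot\nabla Z=0$, and let $a[Z]=\varrho\cdot\nabla Z$. Then, for every $E\in\R^3$,
\[
v\cdot\nabla Z+\Omega a[Z]=0,\qquad E\cdot\nabla_va[Z]=\frac{E\wedge b}{\abs{B}}\cdot\nabla Z,\qquad\gy{v\cdot\nabla_xa[Z]}=v_d\cdot\nabla Z .
\]
\end{lemma}

\begin{proof}
We have $a[Z]=v\cdot c$ with $c=b\wedge\nabla Z/\abs{B}$, and the first two identities follow. Since $\gy{v\otimes v}=v_\parallel^2\,b\otimes b+\frac12\abs{v_\perp}^2(I-b\otimes b)$,
\[
\gy{v\cdot\nabla_xa[Z]}=\Big(v_\parallel^2-\frac{\abs{v_\perp}^2}2\Big)\,b\cdot(b\cdot\nabla)c+\frac{\abs{v_\perp}^2}2\dv c .
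\]
Let $\mathbf k=(b\cdot\nabla)b$. From $b\cdot c=0$ we get $b\cdot(b\cdot\nabla)c=\nabla Z\cdot(b\wedge\mathbf k)/\abs{B}$. The part of $\operatorname{curl}b$ orthogonal to $b$ is $b\wedge\mathbf k$, so
\[
\dv c=\nabla Z\cdot\operatorname{curl}\frac b{\abs{B}}=\nabla Z\cdot\Big(\frac{b\wedge\mathbf k}{\abs{B}}+\frac{b\wedge\nabla\abs{B}}{\abs{B}^2}\Big).
\]
Adding the two contributions gives the third identity.
\end{proof}

We compute with $X$ as an independent variable. Let $\Psi=\delta\phi$, $\nabla_\delta=\nabla_x+\delta^{-1}\nabla_\perp$ and
\[
\Tr=\partial_t+v\cdot\nabla_\delta+\big(-\nabla_\delta\Psi+\delta^{-1}v\wedge B\big)\cdot\nabla_v .
\]
After restriction to $X=Y/\delta$, the operator $\nabla_\delta$ becomes the gradient in $x$, and $\Tr$ becomes the Vlasov operator with potential $U_\delta$. For $Z$ as in Lemma \ref{lem:gc} we set
\[
Z_\delta=Z+\delta a[Z],\qquad\Gamma[Z]=v\cdot\nabla_xa[Z]+\frac{b\wedge\nabla_\perp\phi^\flat}{\abs{B}}\cdot\nabla Z .
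\]
The lemma and the chain rule give $\gy{\Gamma[Z]}=(v_d+v_E)\cdot\nabla Z$, together with
\begin{align}
\Tr Z_\delta&=\delta\,\Gamma[Z]^\sharp-\delta^2\nabla_x\phi\cdot\nabla_va[Z],\label{TZ}\\
\Tr H^\sharp&=\Big(\delta^{-1}\Omega H+\partial_tH+v\cdot\nabla_xH-\nabla_\perp\phi^\flat\cdot\nabla_vH+\sum_j\Gamma[Y_j]\partial_{X_j}H\Big)^\sharp-\delta\nabla_x\phi\cdot\nabla_v(H^\sharp).\label{TH}
\end{align}

We fix a smooth function $0\leq\chi\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and we set $V=\abs{\log\delta}^{2/3}$. For every fixed $C$ we have $e^{CV}=\delta^{-o(1)}$, while $e^{-V^2/C}$ is smaller than any power of $\delta$.

\subsection{Proof of Theorem \ref{theo:main}}

We build an approximate solution $G$ and verify the hypotheses (H1)--(H3) of Theorem \ref{theo:stab} below. In this proof, $O(\delta^j)$ denotes a function which is bounded by $C\delta^je^{C\abs{v}}$ together with its derivatives of order at most $2$ in $(t,x)$. For functions independent of $v$ the exponential is omitted. In Steps 3 and 4 we use one of these two derivatives, and the resulting bounds hold with one derivative in $x$. All constants are independent of $\lambda$.

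\subsubsection*{Step 1: the approximate solution}

Let $W=\theta\log(n(2\pi\theta)^{-3/2})$. Then $\log M=(W-\abs{v}^2/2)/\theta$ and $\kappa=\nabla W-\log M\,\nabla\theta$. Define
\[
S=\partial_t(h-\phi^\flat)+v\cdot\nabla_xh-\nabla_\perp\phi^\flat\cdot\nabla_vh+\sum_j\Gamma[Y_j]\partial_{X_j}h+\Gamma[W]-\log M\ \Gamma[\theta].
\]
Since $h$ is gyrotropic, the part of $\nabla_vh$ orthogonal to $b$ is a gyrotropic multiple of $v_\perp$. By Lemma \ref{lem:gc}, $v_\perp\cdot\nabla_\perp\phi^\flat=\Omega\phi^\flat$. Hence the third term of $S$ has zero gyroaverage, and $\gy{S}$ is the left-hand side of the first equation of \eqref{GK}. Therefore $\gy{S}=0$, and \eqref{Omegainv} provides $h_2$ such that $\Omega h_2=-S$.

Choose $c_0\in(0,1]$ such that $\theta_\delta\geq\theta/2$ when $\abs{v}\leq2c_0/\delta$. Outside $\Lambda$ we let $\theta_\delta=\theta$ and $W_\delta=W$. We set
\begin{gather*}
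\Theta=1+\chi\Big(\frac{\delta\abs{v}}{c_0}\Big)(\theta_\delta-1),\qquad
w=\chi\Big(\frac{\delta\abs{v}}{c_0}\Big)W_\delta+\chi\Big(\frac{\abs{v}}V\Big)(\delta h+\delta^2h_2)^\sharp,\\
G=\exp\Big(\frac{w-\Psi-\abs{v}^2/2}{\Theta}\Big).
\end{gather*}
For $\abs{v}\leq V$, Taylor's formula gives
\begin{equation}\label{Gexp}
G=M\Big(1+\frac\delta\theta\big(\varrho\cdot\kappa+h^\sharp-\phi\big)+O(\delta^2)\Big).
\end{equation}
Because of the Gaussian decay of $G$, the region $\abs{v}\geq V$ contributes $O(\delta^{10})$ to all the velocity integrals below.

\subsubsection*{Step 2: the Vlasov equation}

The bounds (H1) are immediate from the definitions. The bounds (H2) follow from \eqref{TZ} and \eqref{TH}, because $\Omega h=0$, $\Omega\abs{v}=0$, $\abs{\nabla_\delta\Psi}\leq C$ and $\delta e^{CV}\leq1$. For $\abs{v}\leq V$, the residual $r=\Theta\,\Tr\log G$ is
\begin{equation}\label{rsmall}
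r=\Tr W_\delta-\log G\ \Tr\theta_\delta-\delta\partial_t\phi+\Tr(\delta h+\delta^2h_2)^\sharp=\delta(S+\Omega h_2)^\sharp+O(\delta^2)=O(\delta^2).
\end{equation}
Here we used \eqref{TZ}, \eqref{TH} and $\log G=\log M+O(\delta)$. This is the first bound in (H3).

\subsubsection*{Step 3: the Poisson equation and the conservation of charge}

We have $\A\Psi=\delta(\tau-\lambda^2\Delta_\perp)\phi+O(\delta^2)$. Since $\varrho\cdot\kappa$ is odd in $v$, \eqref{Gexp} and the second equation of \eqref{GK} give
\[
s:=\A\Psi-(\rho_G-n)=O(\delta^2).
\]
Let $j_G=\int vG\,dv$. Integrating $\Tr G=Gr/\Theta$ in $v$, we get $\partial_t\rho_G+\nabla_\delta\cdot j_G=O(\delta^2)$. Hence
\begin{equation}\label{qsmall}
q:=\A\partial_t\Psi+\nabla_\delta\cdot j_G=O(\delta^2).
\end{equation}
In case (a) we have $\norme{\zeta}_{L^2}\leq\tau^{-1/2}\norme{\zeta}_\A$, so (H3) is proved.

\subsubsection*{Step 4: the mean current in case (b)}

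When $\tau=0$, the norm $\norme{\cdot}_\A$ is weak at long wavelengths, and we must gain one more power of $\delta$ on the average of $q$. We denote averages in $X$ by a bar. Now $\Theta=1$ and $\bar h=\bar\phi=0$, so for $\abs{v}\leq V$,
\[
\bar G=M\Big(1+\delta^2\bar h_2+\frac{\delta^2}2\,\overline{(h^\sharp-\phi)^2}+O(\delta^3)\Big).
\]
Thus $b\cdot\bar j_G=\delta^2c(t,x)+O(\delta^3)$, where $c$ does not depend on $\delta$. Since $\Omega v_\parallel=0$, we may replace $h_2$ by $h_2-c\,v_\parallel$ without affecting the previous steps. After this replacement, $b\cdot\bar j_G=O(\delta^3)$.

For the other components we use the momentum balance. With $P=\int v\otimes v\,G\,dv$,
\[
\delta^{-1}j_G\wedge B=\partial_tj_G+\nabla_\delta\cdot P+\rho_G\nabla_\delta\Psi+O(\delta^2).
\]
We have $\bar j_G=O(\delta^2)$ and $\bar P=I+O(\delta^2)$. Moreover $\rho_G=1-\delta\lambda^2\Delta_\perp\phi+O(\delta^2)$ and $\nabla_\delta\Psi=\nabla_\perp\phi+\delta\nabla_x\phi$. The functions $\nabla_\perp\phi$, $\nabla_x\phi$ and $\Delta_\perp\phi\,\nabla_\perp\phi$ have zero average in $X$. Averaging the balance therefore gives $\bar j_G\wedge B=O(\delta^3)$. We conclude that $\bar q=\nabla_x\cdot\bar j_G=O(\delta^3)$.

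Let $Q=\nabla_\perp\Delta_\perp^{-1}(q-\bar q)$. The operator $\nabla_\perp\Delta_\perp^{-1}$ and its derivatives in $x$ are convolutions on $\T^2$ with integrable kernels. By \eqref{qsmall}, $\abs{Q}+\abs{\nabla_xQ}\leq C\delta^2$. Also
\[
q=\delta\nabla_\delta\cdot Q-\delta\nabla_x\cdot Q+\bar q .
\]
We now restrict to $X=Y/\delta$. Then $q$ is a divergence, so it has zero mean on $\T^3$. An integration by parts and Poincar\'e's inequality give
\[
\Big|\int q\zeta\,dx\Big|\leq C\delta^3\norme{\nabla\zeta}_{L^2}=C\lambda^{-1}\delta^2\norme{\zeta}_\A .
\]
This proves (H3) in case (b).

\subsubsection*{Step 5: conclusion}

Let $p=\log(f_\delta/G)$. By \eqref{Gexp}, $\abs{p}\leq C\delta^2e^{C\abs{v}}$ for $\abs{v}\leq V$, and $\abs{p}\leq C(1+\abs{v}^2)$ everywhere. We have
\[
\eta(f|G)=\eta(f|f_\delta)+(f-f_\delta)\,p+\eta(f_\delta|G),
\]
and the last term has integral at most $C\delta^4$. We bound the middle term by Young's inequality \eqref{young}, applied to $p/C'$ with $C'$ a large constant. This gives $\iint\eta(f|G)\leq C\iint\eta(f|f_\delta)+C\delta^4$. The same argument applies with $G$ and $f_\delta$ exchanged. Hence $\Dd+\delta^4$ is comparable to the quantity $\Hh+\delta^4$ of Theorem \ref{theo:stab}. That theorem gives \eqref{concl} after increasing $C$. \qed

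\begin{proof}[Proof of Corollary \ref{cor}]
We have $e^{C/\lambda}=\delta^{-o(1)}$. So \eqref{small} holds for small $\delta$ if $3<\gamma<\min(\gamma',4)$. The Csisz\'ar--Kullback--Pinsker inequality gives $\norme{f-f_\delta}_{L^1}\leq C\Dd^{1/2}$. This is $o(\delta)$ in general, and $O(\delta^2)$ in the last case of the statement. The maximum in $f_\delta$ is active only for $\abs{v}\geq V$. Finally, $(h_\lambda,\phi_\lambda)$ converges locally uniformly to $(h_{\lambda_0},\phi_{\lambda_0})$ and is dominated by $Ke^{K\abs{v}}$.
\end{proof}

\section{A stability estimate independent of the magnetic field}\label{sec:stab}

\subsection{Main result and preliminaries}

In this section $B$ and $n$ are arbitrary smooth functions, $\tau\geq0$, and there is no fast variable. Let $\Theta(x,v)$, $w(t,x,v)$ and $\Psi(t,x)$ be of class $C^3$, with $w=\Theta-1=0$ for $\abs{v}\geq2/\delta$. We set
\[
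G=\exp\Big(\frac{w-\Psi-\abs{v}^2/2}{\Theta}\Big),\qquad\Tr=\partial_t+v\cdot\nabla_x+\big(-\nabla\Psi+\delta^{-1}v\wedge B\big)\cdot\nabla_v .
\]
The three residuals of $(G,\Psi)$ are
\[
r=\Theta\,\Tr\log G,\qquad s=\A\Psi-(\rho_G-n),\qquad q=\A\partial_t\Psi+\dv j_G .
\]
We assume that, for some $K\geq1$ and with $V=\abs{\log\delta}^{2/3}$, the following bounds hold on $[0,T]$:
\begin{itemize}
\item[(H1)] $K^{-1}\leq\Theta\leq K$, \ $\abs{w}+\abs{\Psi}\leq K$, \ $\abs{\nabla_v\Theta}\leq K\delta$, \ $\abs{\nabla_vw}\leq K\delta e^{K\min(\abs{v},V)}$;
\item[(H2)] $\abs{\Tr\Theta}\leq K\delta(1+\abs{v}^2)$, \ $\abs{\Tr w-\partial_t\Psi}\leq K(1+\abs{v}^2)$;
\item[(H3)] $\abs{r}\leq K\delta^2e^{K\abs{v}}$ for $\abs{v}\leq V$, \ $\norme{s}_{L^2}\leq K\delta^2$, \ $\abs{\int q\zeta}\leq K\lambda^{-1}\delta^2\norme{\zeta}_\A$ for all $\zeta\in H^1$.
\end{itemize}

\begin{theorem}\label{theo:stab}
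Let $\gamma>3$. There exist $C,\delta_0>0$, depending only on $K,T,C_0,\gamma$, such that the following holds for $\delta\leq\delta_0$. Let $f\leq C_0$ be a weak solution of \eqref{VPB} and
\[
\Hh(t)=\iint\Theta\,\eta(f|G)\,dx\,dv+\frac12\norme{U-\Psi}_\A^2 .
\]
If $e^{C/\lambda}(\Hh(0)+\delta^4)\leq\delta^\gamma$, then $\Hh(t)\leq e^{C/\lambda}(\Hh(0)+\delta^4)$ for all $t\in[0,T]$.
\end{theorem}

We collect a few facts before the proof. Let $\beta(z)=z\log z-z$. For a weak solution, $\rho_f\in L^\infty_tL^{5/3}_x$, so $\nabla U\in L^\infty_tW^{1,5/3}_x\subset L^\infty_tL^3_x$. By the renormalization theorem of DiPerna and Lions \cite{DL89} for divergence-free $W^{1,1}_{loc}$ vector fields, $\beta(f)$ is a weakly continuous solution of the same transport equation as $f$. Testing with $\chi(\abs{v}/R)$ and letting $R\to\infty$ shows that $\iint\beta(f)$ is conserved. Indeed $\abs{\beta(f)}\leq Cf^{2/3}$, and $\int f^{2/3}dv$ is bounded in $L^{3/2}_x$ by the energy.

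Young's inequality for the entropy reads
\begin{equation}\label{young}
p\,(f-g)\leq\eta(f|g)+g\,(e^p-1-p),\qquad p\in\R .
\end{equation}
From now on $\eta=\eta(f|G)$ and $\epsilon(t,x)=\int\eta\,dv$. We will use that
\begin{equation}\label{split}
\frac{(f-G)^2}{4G}\leq\eta\leq\abs{f-G}\quad\text{if }f\leq2G,\qquad\qquad f\leq C\eta\quad\text{if }f>2G,
\end{equation}
and that, for $0\leq z\leq C$,
\begin{equation}\label{betab}
\abs{\beta(z)}\leq C\abs{\log\delta}\,z+\delta^{20}.
\end{equation}

\begin{lemma}\label{lem:dens}
Write $\rho_f-\rho_G=\rho_1+\rho_2$, where $\rho_1$ and $\rho_2$ are the integrals of $f-G$ over $\{f\leq2G\}$ and over $\{f>2G\}$. Then
\[
\rho_1^2+\rho_2+\rho_2^{5/3}\leq C\epsilon,\qquad\int_{\abs{v}\geq V}(1+\abs{v}^2)(f+G)\,dv\leq C(\epsilon+\delta^{10}).
\]
\end{lemma}

\begin{proof}
By (H1), $G\leq Ce^{-\abs{v}^2/C}$. The second bound follows from \eqref{young} with $p=c(1+\abs{v}^2)$ and $c$ small. The same choice gives $\int\abs{v}^2f\,dv\leq C(1+\epsilon)$. Since $f\leq C_0$, the usual interpolation inequality yields $\rho_f^{5/3}\leq C(1+\epsilon)$. By \eqref{split} we have $\rho_1^2\leq C\epsilon$ and $0\leq\rho_2\leq C\epsilon$. To bound $\rho_2^{5/3}$, use $\rho_2\leq C\epsilon$ where $\epsilon\leq1$, and $\rho_2\leq\rho_f$ where $\epsilon\geq1$.
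\end{proof}

\subsection{Proof of Theorem \ref{theo:stab}}

Using $\Theta\log G=w-\Psi-\abs{v}^2/2$ and $\A U=\rho_f-n$, we can write
\[
\Hh=\mathcal E+\iint\big(\Theta\beta(f)-fw+\Theta G\big)+\int n\Psi+\frac12\norme{\Psi}_\A^2 .
\]
Let $\xi=\nabla(U-\Psi)$, so that $f$ and $\beta(f)$ are transported by $\Tr-\xi\cdot\nabla_v$. We test their equations with $w$ and $\Theta-1$, and we use the energy inequality and the conservation of $\iint\beta(f)$. We obtain that $\Hh(t)-\Hh(0)$ is at most the time integral of
\[
\iint\big(\beta(f)\Tr\Theta-f\Tr w+G\,\Tr\Theta+Gr\big)+\int(n+\A\Psi)\,\partial_t\Psi+\iint\xi\cdot\big(f\nabla_vw-\beta(f)\nabla_v\Theta\big).
\]
We have the identities
\[
\Tr w=r+\partial_t\Psi+\log G\ \Tr\Theta,\qquad\int\big(G\nabla_vw-\beta(G)\nabla_v\Theta\big)\,dv=j_G ,
\]
the second of which follows by integrating by parts in $v$. Together with $\rho_f-n-\A\Psi=\A(U-\Psi)$, they turn the previous expression into $I_1+I_2+I_3$, where
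\begin{gather*}
I_1=\iint\big(\eta\,\Tr\Theta-(f-G)\,r\big),\qquad I_2=-\int(U-\Psi)\,q,\\
I_3=\iint\xi\cdot\Big((f-G)\nabla_vw-\big(\beta(f)-\beta(G)\big)\nabla_v\Theta\Big).
\end{gather*}
Let $y=\Hh+\delta^4$. By (H3), $I_2\leq C\lambda^{-1}y$.

We turn to $I_1$. For $\abs{v}\leq V$ we have $\abs{\Tr\Theta}\leq1$ and $\abs{r}\leq1$. By \eqref{young} and (H3), this region contributes at most $Cy$. For $\abs{v}\geq V$, we use $\eta=\beta(f)-\beta(G)-(f-G)\log G$ to rewrite the integrand as
\[
\big(\beta(f)-\beta(G)\big)\Tr\Theta-(f-G)(\Tr w-\partial_t\Psi).
\]
By (H2) and \eqref{betab}, it is bounded by
\[
C(1+\abs{v}^2)\big(f+G+\delta^{21}\mathbf 1_{\abs{v}\leq2/\delta}\big).
\]
Lemma \ref{lem:dens} then gives $I_1\leq Cy$.

It remains to estimate $I_3$. On $\{f\leq2G\}$ we have $\abs{\beta(f)-\beta(G)}\leq C(1+\abs{v}^2)\abs{f-G}$. By (H1), \eqref{split} and the Cauchy--Schwarz inequality, this set contributes at most
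\[
C\delta\int\abs{\xi}\,\epsilon^{1/2}dx\leq C\lambda^{-1}y .
\]
By (H1) and \eqref{betab}, the set $\{f>2G\}$ contributes at most
\[
C\delta e^{KV}\int\rho_2\abs{\xi}\,dx+C\delta^{18}\norme{\xi}_{L^1},
\]
and the last term is bounded by $C\lambda^{-1}y$. Now $\xi=\nabla\A^{-1}(\rho_1-s)+\nabla\A^{-1}\rho_2$, where the means are removed if $\tau=0$. For $1<p<3$,
\[
\norme{\nabla\A^{-1}u}_{L^{3p/(3-p)}}\leq C_p(\lambda\delta)^{-2}\norme{u}_{L^p}.
\]
For $\tau=0$ this is the Hardy--Littlewood--Sobolev inequality. The general case follows from it because $\tau\A^{-1}$ is a contraction on $L^p$. We apply it with $p=2$ and $p=3/2$. Lemma \ref{lem:dens} gives $\norme{\rho_2}_{L^p}^p\leq Cy$ for $1\leq p\leq5/3$, so
\[
\int\rho_2\abs{\xi}\,dx\leq\frac{C}{(\lambda\delta)^2}\Big(\norme{\rho_2}_{L^{6/5}}\norme{\rho_1-s}_{L^2}+\norme{\rho_2}_{L^{3/2}}^2\Big)\leq\frac{C}{(\lambda\delta)^2}\,y^{4/3}.
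\]
Collecting the estimates, we arrive at
\begin{equation}\label{gronwall}
y(t)\leq z(t):=y(0)+C_1\int_0^t\Big(\frac y\lambda+\frac{e^{KV}}{\lambda^2\delta}\,y^{4/3}\Big)dt' .
\end{equation}

Take $C=2C_1T+1$. The smallness assumption implies $\lambda^{-1}\leq4\abs{\log\delta}$. Since $\gamma>3$, for $\delta\leq\delta_0$ the second term in the integral is smaller than the first as long as $z\leq\delta^\gamma$. On that time interval, $z\leq e^{2C_1T/\lambda}y(0)<\delta^\gamma$. As $z$ is continuous, the interval is all of $[0,T]$. \qed

\section{Well-posedness of the gyrokinetic equations}\label{sec:WP}

\subsection{Preliminaries and notations}

Let $\mu=M/\theta$, and let $\norme{\cdot}_0$ be the norm of $L^2(\mu\,dx\,dX\,dv)$. We denote by $\norme{\cdot}_m$ the associated Sobolev norm, with $m$ derivatives in $(x,X,v)$. For $m\geq1$ it is computed in the charts, through a partition of unity in $x$. In case (b) all functions have zero average in $X$. Constants are independent of $\lambda\in[0,1]$.

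We extend $D$ to functions that are not gyrotropic. To do so, we average the vector field $v\cdot\nabla_x$ over the maps $(x,v)\mapsto(x,\mathcal R_\vartheta v)$, which preserve volume and $\abs{v}$. The result is a divergence-free vector field which commutes with these maps and annihilates $\abs{v}$. Its $x$-component is $v_\parallel b$, and its $v$-component is a quadratic polynomial in $v$. Consequently
\[
\mathcal V=D+(v_d+v_E)\cdot\nabla_\perp
\]
is divergence free and annihilates $\abs{v}$, $n$ and $\theta$. It is thus skew-symmetric in $L^2(\mu)$, and remains so after multiplication by a function of $\abs{v}$.

We use Fourier series in $X$. For $k\in\Z^2$, the vector $k_\perp=k_1\nabla Y_1+k_2\nabla Y_2$ has length comparable to $\abs{k}$. The operator $J$ multiplies the $k$-th coefficient by $J_k=\gy{e^{-ik\cdot a}}$, which is the Bessel function of order zero evaluated at $\abs{k_\perp}\abs{v_\perp}/\abs{B}$. The second equation of \eqref{GK} becomes
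\[
\phi_k=p_k\int J_kh_k\,\mu\,dv,\qquad p_k=\Big(\tau+\frac n\theta+\lambda^2\abs{k_\perp}^2\Big)^{-1}.
\]
For any $h$, we define $\phi$ by this formula and set $\Pi h=J\phi$. The operator $\Pi$ acts pointwise in $x$.

\begin{lemma}\label{lem:Pi}
The operator $\Pi$ is self-adjoint in $L^2(\mu)$, and $0\leq\Pi\leq1-c$ for some $c>0$. For all $C'>0$ and $\abs{\alpha}\leq m$,
\[
\norme{\phi}_{H^m}+\norme{e^{C'\abs{v}}\partial^\alpha\nabla_X\Pi h}_0+\norme{(I-\Pi)^{-1}h}_m\leq C\norme{h}_m,\qquad\norme{[\partial^\alpha,\Pi]h}_0\leq C\norme{h}_{m-1}.
\]
\end{lemma}

\begin{proof}
Derivatives of $J_k$ in $(x,v)$ are integrals of the form $\int_0^{2\pi}e^{iz\cos\vartheta}P(\vartheta)\,d\vartheta$, with $z=\abs{k_\perp}\abs{v_\perp}/\abs{B}$ and $P$ a trigonometric polynomial. The decay of Bessel functions gives
\[
\abs{\partial^\alpha J_k}\leq C\big((1+\abs{k})(1+\abs{v})\big)^{\abs{\alpha}}(1+\abs{k}\abs{v_\perp})^{-1/2}.
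\]
Since $1/\abs{v_\perp}$ is locally integrable,
\begin{equation}\label{bessel}
\sup_x\int\abs{\partial^\alpha J_k}^2e^{C'\abs{v}}\mu\,dv\leq C(1+\abs{k})^{2\abs{\alpha}-1}.
\end{equation}
For fixed $x$ and $k$, the operator $\Pi$ is symmetric and nonnegative of rank one, with norm $p_k\int J_k^2\mu\,dv$. In case (a), this norm is at most $n/(n+\tau\theta)$. In case (b) we have $k\neq0$, and it is at most $\int J_k^2\mu\,dv$. This integral is continuous in $x$, smaller than $1$, and tends to $0$ as $\abs{k}\to\infty$. The first claim follows.

All derivatives of $p_k$ are bounded uniformly in $k$ and $\lambda$. The bound on $\phi$ then follows from \eqref{bessel}. By \eqref{bessel} again, if $j$ derivatives fall on the kernel $p_kJ_k(x,v)J_k(x,v')\mu(x,v')$ of $\Pi$, the resulting operator has norm at most $C(1+\abs{k})^{j-1}$. This remains true with the weight $e^{C'\abs{v}}$, which proves the bound on $\nabla_X\Pi h$. In the commutator, at least one derivative falls on the kernel; if $\partial^\alpha$ contains a derivative in $v$, we first integrate by parts in $\Pi\partial^\alpha h$. This proves the last bound. The bound on $(I-\Pi)^{-1}$ follows from it by induction on $m$.
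\end{proof}

\subsection{Proof of Theorem \ref{theo:WP}}

For integers $N\geq1$, let $\chi_N=\chi(\abs{v}/N)$ and consider
\begin{equation}\label{trunc}
(I-\Pi)\partial_th+\chi_N\big(\mathcal Vh+(v_d+v_E)\cdot\kappa\big)=0,\qquad h(0)=h^{in}.
\end{equation}
We fix $\nu=30$ and $m=\nu+4$. For fixed $N$, \eqref{trunc} is a quasilinear symmetric hyperbolic equation. Indeed, by Lemma \ref{lem:Pi}, $I-\Pi$ is a positive symmetrizer whose commutators with derivatives are of lower order, and $v_E$ is as regular as $h$. The usual energy method \cite{K75} gives a unique solution $h^N$ on a time interval independent of $\lambda$, which can be continued as long as $\norme{h^N}_m$ stays bounded.

This solution is gyrotropic by uniqueness. It stays supported in $\Lambda$, because the $L^2$ energy estimate localizes to any union of field lines. In particular, the coefficients may be cut off away from $\Lambda$.

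Let $A=2+\sup_\lambda\norme{\phi(0)}_{C^\nu}$. In Steps 1--3 we work on a time interval contained in $[0,1]$ on which
\begin{equation}\label{boot}
\norme{\phi^N(t)}_{C^\nu}\leq A .
\end{equation}
Constants may depend on $A$ but not on $N$.

\subsubsection*{Step 1: pointwise bounds}

Since $v_E\cdot\nabla_\perp J\phi=0$, the function $g=h-J\phi$ solves
\begin{equation}\label{geq}
\partial_tg+\chi_N\mathcal Vg=-\chi_N\big((D+v_d\cdot\nabla_\perp)J\phi+(v_d+v_E)\cdot\kappa\big).
\end{equation}
By \eqref{boot}, $\abs{\partial^\alpha J\phi}\leq C(1+\abs{v})^{\abs{\alpha}}$ for $\abs{\alpha}\leq\nu$. The flow of $\chi_N\mathcal V$ preserves $\abs{v}$. We measure a variation $(x',X',v')$ of a trajectory by
\[
\abs{x'}+\frac{\abs{X'}+\abs{v'}}{1+\abs{v}}.
\]
In this norm, the coefficients of the linearized flow are bounded by $C(1+\abs{v})$. A trajectory changes chart at most $C(1+\abs{v})$ times, and each change costs a bounded factor. So the first derivatives of the flow are bounded by $Ce^{C\abs{v}}$. Higher derivatives solve the same linear equation, with sources that are polynomial in $\abs{v}$ and in the lower ones. They obey the same type of bound. Integrating \eqref{geq} along the flow, we get
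\begin{equation}\label{ptw}
\abs{\partial^\alpha h^N}\leq Ce^{C\abs{v}},\qquad\abs{\alpha}\leq\nu-1 .
\end{equation}

\subsubsection*{Step 2: high norms}

We localize \eqref{trunc} with the partition of unity, apply $\partial^\alpha$ with $\abs{\alpha}\leq j\leq m$, and pair with $\partial^\alpha h$. The leading term vanishes by skew-symmetry. The remaining terms are bounded in $L^2(\mu)$ as follows.
\begin{itemize}
\item The commutators with $\chi_N(D+v_d\cdot\nabla_\perp)$, including those with the partition of unity, are bounded by $CN^2\norme{h}_j$.
\item The terms containing $\kappa$ are bounded by $C(1+\norme{h}_j)$, by Lemma \ref{lem:Pi}.
\item Consider $\partial^{\alpha'}(\chi_Nv_E)\cdot\partial^{\alpha-\alpha'}\nabla_\perp h$ with $\alpha'\neq0$. If $\abs{\alpha'}<\nu$, it is bounded by $CN^{\abs{\alpha'}}\norme{h}_{j+1-\abs{\alpha'}}$, by \eqref{boot}. If $\abs{\alpha'}\geq\nu$, the second factor carries at most five derivatives. Then \eqref{ptw} and Lemma \ref{lem:Pi} give the bound $C\norme{h}_j$.
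\item The term $[\partial^\alpha,\Pi]\partial_th$ is bounded by $C\norme{\partial_th}_{j-1}$. By \eqref{trunc} and the bound on $(I-\Pi)^{-1}$, this is controlled by the same quantities as above.
\end{itemize}
Let $E_j=\sum_{\abs{\alpha}\leq j}\big((I-\Pi)\partial^\alpha h,\partial^\alpha h\big)_{L^2(\mu)}$, summed over the charts. It is comparable to $\norme{h}_j^2$. We have shown that
\[
\frac d{dt}E_j^{1/2}\leq C\Big(1+N^2\sum_{i\leq j}N^{j-i}E_i^{1/2}\Big).
\]
Gr\"onwall's lemma, applied to $N^m+\sum_jN^{m-j}E_j^{1/2}$, gives
\begin{equation}\label{high}
\norme{h^N(t)}_m\leq CN^me^{CN^2t}.
\end{equation}

\subsubsection*{Step 3: differences}

Assume \eqref{boot} for both $N$ and $N+1$. The difference $d=h^{N+1}-h^N$ satisfies
\begin{align*}
(I-\Pi)\partial_td+\chi_{N+1}\mathcal V^{N+1}d={}&-\chi_{N+1}\frac{b\wedge\nabla_\perp\Pi d}{\abs{B}}\cdot(\nabla_\perp h^N+\kappa)\\
&-(\chi_{N+1}-\chi_N)\big(\mathcal V^Nh^N+(v_d+v_E^N)\cdot\kappa\big).
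\end{align*}
By \eqref{ptw} and Lemma \ref{lem:Pi}, the first term on the right has norm at most $C\norme{d}_0$. The second is supported in $\abs{v}\geq N$ and bounded by $Ce^{C\abs{v}}$, so its norm is at most $Ce^{-cN^2}$. The $L^2$ energy estimate gives $\norme{d}_0\leq Ce^{-cN^2}$.

The potentials depend on five variables, and $H^{m-1}\subset C^\nu$ in dimension five. Interpolating with \eqref{high}, we find $T_1>0$ and $c_1>0$, independent of $N$, such that
\begin{equation}\label{tele}
\norme{\phi^{N+1}(t)-\phi^N(t)}_{C^\nu}\leq\varepsilon_N:=CN^me^{-c_1N^2},\qquad t\leq T_1 .
\end{equation}

\subsubsection*{Step 4: conclusion}

Choose $N_0$ such that $\sum_{N\geq N_0}\varepsilon_N\leq1/2$. Then choose $T\leq T_1$ such that $h^{N_0}$ exists on $[0,T]$ and $\norme{\phi^{N_0}}_{C^\nu}\leq A-1$ there. Suppose that $h^{N_0},\dots,h^N$ exist on $[0,T]$ and satisfy \eqref{boot}. As long as $h^{N+1}$ satisfies \eqref{boot}, estimate \eqref{tele} improves this bound to $A-1/2$, and \eqref{high} allows us to continue the solution. By induction, all the $h^N$ with $N\geq N_0$ exist on $[0,T]$ and satisfy \eqref{boot}.

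Consequently $h^N$ converges in $L^2(\mu)$ and $\phi^N$ converges in $C^\nu$, uniformly in time. The limit solves \eqref{GK}, and Step 1 shows that it satisfies \eqref{ptw}.

Time derivatives are recovered from the equation. Equation \eqref{geq}, with $\chi_N$ replaced by $1$, bounds $\partial_tg$ pointwise at the cost of one derivative. Since $h=(I-\Pi)^{-1}g$, Lemma \ref{lem:Pi} and the Sobolev embedding then bound $\partial_t\phi$, and hence $\partial_th$, at the cost of three more. We repeat this argument, losing four derivatives each time. As $\nu=30$, all derivatives of order at most $7$ are bounded by $Ke^{K\abs{v}}$, with $K$ independent of $\lambda$.

Uniqueness among regular solutions follows from the $L^2$ estimate of Step 3 without the cutoffs. Continuity in $\lambda$ follows from the uniform bounds, the Arzel\`a--Ascoli theorem and uniqueness. \qed

\end{document}
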